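# Microlocal analysis of the persistent nodal hypersurface problem on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the restriction of high frequency eigenfunctions on a torus to a fixed real analytic hypersurface $\Sigma$. The canonical relation of the restriction operator is 2–1, so the data can be small when waves cancel in mirror pairs. We continue this relation to the complex points of $\Sigma$ and show that the cancellation cannot be sustained there unless $\Sigma$ is a cylinder. For every other $\Sigma$ we obtain $\|u\|_{L^2(\Sigma)}\ge e^{-\varepsilon\lambda}\|u\|$ for all eigenfunctions of large frequency $\lambda$. This holds in every dimension, on every flat torus and for every analytic potential, and it survives small analytic perturbations of the metric. We also determine, on every flat torus, exactly which hypersurfaces lie in the nodal sets of Laplace eigenfunctions of arbitrarily large frequency.

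## 1. Introduction

We consider a torus $\mathbb R^d/\Lambda$, $d\ge2$, and a fixed piece $\Sigma$ of a real analytic hypersurface, which may be thought of as a detector. An eigenfunction $u$ with eigenvalue $\lambda^2$ is invisible to the detector if it vanishes on $\Sigma$. We call $\Sigma$ *persistent* if this happens for arbitrarily large $\lambda$. Bourgain and Rudnick [4] asked which hypersurfaces are persistent. Toth and Zelditch [12, 13] raised the quantitative form of the question: which $\Sigma$ are *good*, in the sense that
$$\|u\|_{L^2(\Sigma)}\ge e^{-C\lambda}\|u\| \tag{1.1}$$
for all eigenfunctions of large frequency? This is the hypothesis needed to bound the intersection of $\Sigma$ with the nodal set.

The closest earlier work is [4], which treats the Laplacian of the square torus. There it is shown that the persistent curves for $d=2$ are segments of closed geodesics, and that hypersurfaces with nonzero Gauss–Kronecker curvature are never persistent. Curved cylinders can be persistent, as the eigenfunctions $w(x_1,x_2)\cos jx_3$ show. The proof in [4] passes to the complex domain and uses the clustering of lattice points on spheres. For curved $\Sigma$ and $d=2,3$, uniform $L^2$ bounds are given in [5].

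Other results concern special sequences of eigenfunctions. Hezari and Rivière [9] and Toth and Zelditch [13] treat subsequences of density one, and El-Hajj and Toth [8] treat quantum ergodic sequences and convex curves in plane domains. Once a potential is added or the metric is perturbed, toral eigenfunctions are no longer trigonometric polynomials. In that setting we know of no earlier result which gives (1.1), or excludes persistence, for the full sequence of eigenfunctions and a general curved $\Sigma$.

Here we show that cylinders are the only obstruction. If no constant direction is tangent to all of $\Sigma$, then (1.1) holds with any $C>0$, on any flat torus and with any analytic potential. For given $\Sigma$ and $C$, it also holds for all analytic metrics close enough to the flat one. We assume nothing about the Gauss–Kronecker curvature and we do not count lattice points.

Our starting point is the analysis of the toric section transform of Compton tomography by Webber and Quinto [15]. They split a 2–1 canonical relation into two branches, each of which satisfies the Bolker assumption, and conclude that a singularity can be confused only with one explicit partner. The restriction operator has the same structure, and the partner of a covector is its mirror image in the tangent plane. Mirror points are also familiar from spherical means [1], radar imaging [11] and restriction problems [13]. On the real hypersurface both partners may be present. We show that at almost every complex point of a non-flat $\Sigma$ a single covector dominates, and that a single branch cannot produce small data.

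Several tools are borrowed. Plurisubharmonic limits of eigenfunctions are used as in Zelditch [16]. The argument by touching test functions is modelled on viscosity solutions [6]. The division into resonant and non-resonant directions is in the spirit of [3].

In section 2 we recall some definitions and two classical results. In section 3 we introduce the restriction transform, and in section 3.1 we analyse one branch of its canonical relation. In section 3.2 we describe the growth of waves in the complex domain. The lower bound is proved in section 3.3, and the persistent hypersurfaces are classified in section 3.4. In section 4 we give consequences for nodal intersections and for the spherical mean transform.

## 2. Definitions and background

For $v,w\in\mathbb C^d$ we write $v\cdot w=\sum v_iw_i$, without conjugation, and $v^\perp=\{w\in\mathbb C^d: v\cdot w=0\}$. The Hermitian norm is $|v|$. Points are written $z=x+iy=(z',z_d)$. For a smooth function $\Phi$ we put $2\partial\Phi=\nabla_x\Phi-i\nabla_y\Phi$. On holomorphic functions, $\nabla$ and $\Delta$ are taken in $z$.

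**Definition 2.1.** A *hypersurface* is a nonempty, connected, embedded real analytic submanifold $\Sigma\subset\mathbb R^d$ of dimension $d-1$. It may be arbitrarily small. We set
$$L(\Sigma)=\{v\in\mathbb R^d : v\in T_x\Sigma\text{ for all }x\in\Sigma\}.$$
We call $\Sigma$ a *cylinder* if $L(\Sigma)\ne\{0\}$, and *flat* if $\dim L(\Sigma)=d-1$.

By analyticity, $L(\Sigma)$ is unchanged when $\Sigma$ is replaced by a connected open piece. Hypersurfaces in a torus are treated by lifting such a piece to $\mathbb R^d$.

**Proposition 2.2** ([10, Theorem 4.1.9]). *Let $\psi_j$ be plurisubharmonic functions on a connected open set, locally uniformly bounded above, which do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\psi$. Along this subsequence,*
$$\limsup_{j\to\infty}\ \sup_K(\psi_j-f)\le\sup_K(\psi-f) \tag{2.1}$$
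*for every compact set $K$ and every continuous function $f$ on $K$.*

The means of $\psi_j$ over a ball centred at $z_0$ converge to the mean of $\psi$, which is at least $\psi(z_0)$. So for every $z_0$,
$$\text{there are } w_j\to z_0\text{ with }\liminf\psi_j(w_j)\ge\psi(z_0). \tag{2.2}$$

**Proposition 2.3** (Alexandrov; see [14, Theorem 14.25]). *Let $H$ be convex on an open ball in $\mathbb R^d$. At almost every $y$, $H$ is differentiable and there is a real symmetric matrix $B\ge0$ such that*
$$H(y+h)=H(y)+\nabla H(y)\cdot h+O(|h|^2),\qquad \nabla H(y+h)=\nabla H(y)+Bh+o(|h|).$$
*In the second formula $y+h$ runs over the points where $H$ is differentiable.*

## 3. A restriction transform

Fix a lattice $\Lambda\subset\mathbb R^d$ and a number $\sigma>0$. The dual lattice is $\Lambda^*=\{k: k\cdot\ell\in2\pi\mathbb Z\text{ for all }\ell\in\Lambda\}$. We consider the equation
$$\mathcal Lu:=\Delta u+\lambda^2u+\sum_{|\alpha|\le2}\lambda^{2-|\alpha|}c_\alpha(x)\,\partial_x^\alpha u=0,\qquad\lambda>0. \tag{3.1}$$
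The coefficients $c_\alpha$ are complex valued and $\Lambda$-periodic. We measure their size through their Fourier coefficients, by
$$\|c\|=\sum_{\alpha}\sum_{k\in\Lambda^*}|\hat c_\alpha(k)|e^{2\sigma|k|}.$$
We have $\mathcal L=\lambda^2p(x,-i\nabla/\lambda)$, where
$$p(z,\xi)=1-\xi\cdot\xi+\sum_\alpha c_\alpha(z)(i\xi)^\alpha .$$

A *wave* is a smooth solution $u\not\equiv0$ of (3.1) on $\mathbb R^d$ such that, for some $\kappa\in\mathbb R^d$, $u(x+\ell)=e^{i\kappa\cdot\ell}u(x)$ for all $\ell\in\Lambda$. Thus
$$u(x)=\sum_{k\in\kappa+\Lambda^*}a_ke^{ik\cdot x},\qquad\|u\|^2:=\sum_k|a_k|^2 .$$
The *restriction transform* is $\mathcal Ru=u|_\Sigma$. We have two families of examples in mind.

* Eigenfunctions of $-\Delta+q$ on $\mathbb R^d/\Lambda$, with $q$ real valued and analytic, are waves. If $\sigma$ is small, then $\|c\|=O(\lambda^{-2})$.
* Laplace eigenfunctions of a Riemannian metric on $\mathbb R^d/\Lambda$ are waves. If the metric extends holomorphically to $|y|<3\sigma$ and is uniformly close to the Euclidean metric there, then $\|c\|$ is small for all $\lambda\ge1$.

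This section contains our two main results. Theorem 3.5 bounds $\mathcal R$ from below when $\Sigma$ is not a cylinder. Theorem 3.9 says when $\mathcal R$ fails to be injective on infinitely many eigenspaces.

After a translation and a permutation of the coordinates, a piece of $\Sigma$ is a graph $x_d=g(x')$ with $g(0)=0$. We extend $g$ holomorphically to a polydisc about $0$ and set
$$P(z)=z_d-g(z'),\qquad V=\{P=0\},\qquad\nu=\nabla P=(-\nabla g,1).$$
Throughout sections 3.1–3.3, $u_j$ denotes a sequence of solutions of (3.1), with frequencies $\lambda_j$, coefficients $c^{(j)}$, operators $\mathcal L_j$ and symbols $p_j$, such that
$$\lambda_j\to\infty,\qquad\|c^{(j)}\|\to0. \tag{3.2}$$

### 3.1. Microlocal properties of $\mathcal R$

The characteristic covectors of the limiting equation are the $\omega\in\mathbb C^d$ with $\omega\cdot\omega=1$. At a point $z\in V$, the complexified canonical relation of $\mathcal R$ restricts $\omega$ to $T_zV=\nu(z)^\perp$. We call $\omega$ *glancing* if $\omega\cdot\nu(z)=0$.

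We first separate the two branches of this relation. Part (ii) below plays the role that the Bolker assumption plays in [15]: on one branch, a covector is a smooth function of its tangential part.

**Proposition 3.1.** *Let $z_0\in V$, $|\operatorname{Im}z_0|<2\sigma$ and $\nu_0=\nu(z_0)$. Let $\omega\cdot\omega=1$ and $b=\omega\cdot\nu_0\neq0$.*

*(i) If $\nu_0\cdot\nu_0\ne0$, exactly one other characteristic covector has the same restriction to $T_{z_0}V$ as $\omega$. It is the mirror image $\omega-2b\nu_0/(\nu_0\cdot\nu_0)$.*

*(ii) Let $\zeta$ be a smooth $\mathbb C^d$-valued function with $\zeta(z_0)=\omega$. On a fixed neighbourhood of $z_0$, for all large $j$, there are smooth functions $s_j$ such that*
$$p_j\big(z,\zeta(z)+s_j(z)\nu(z)\big)=0 .$$
*They converge in $C^\infty$ to a function $s$ with $s(z_0)=0$.*

*Proof.* The covectors with the same restriction as $\omega$ are $\omega+t\nu_0$. Such a covector is characteristic when $2bt+(\nu_0\cdot\nu_0)t^2=0$, which gives (i). The root $t=0$ is simple, and a simple root is locally a holomorphic function of the coefficients of the polynomial. We apply this to $t\mapsto p_j(z,\zeta+t\nu)$, whose coefficients converge in $C^\infty$ by (3.2), and obtain (ii). ∎

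We now show that a single non-glancing branch is always seen in the data. For orientation, the plane wave $u=e^{i\lambda\omega\cdot z}$ satisfies $-2i\,\partial(\lambda^{-1}\log|u|)=\omega$. A mirror pair, such as $\sin\lambda z_d$, has the limit $|y_d|$, and no smooth function touches this from above on $\{z_d=0\}$.

**Theorem 3.2.** *Let $z_0\in V$ with $|\operatorname{Im}z_0|<2\sigma$. Suppose that the $u_j$ are holomorphic near $z_0$, and that $\lambda_j^{-1}\log|u_j|$ converges there in $L^1_{\rm loc}$ to a plurisubharmonic function $\psi$. Assume:*

*(a) there is a real $\gamma<\psi(z_0)$ such that $|u_j|\le e^{\gamma\lambda_j}$ on a fixed neighbourhood of $z_0$ in $V$;*

*(b) there is a smooth real function $\varphi\ge\psi$ near $z_0$, with $\varphi(z_0)=\psi(z_0)$, such that $\omega=-2i\,\partial\varphi(z_0)$ satisfies $\omega\cdot\omega=1$.*

*Then $\omega\cdot\nu(z_0)=0$.*

*Proof.* Suppose that $b=\omega\cdot\nu(z_0)\ne0$.

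*Step 1: a weight adapted to the branch.* Let $\tilde\varphi=\varphi+|z-z_0|^2$ and $\zeta=-2i\,\partial\tilde\varphi$. Take $s_j$ and $s$ from Proposition 3.1, and put $\xi_j=\zeta+s_j\nu$. For a constant $M>0$ define
$$\Phi_j=\tilde\varphi+\operatorname{Re}(is_jP)+M|P|^2,\qquad\theta_j=-2i\,\partial\Phi_j .$$
Differentiation gives
$$\theta_j=\xi_j+E_j-2iM\bar P\nu,\qquad E_j=P\,\partial s_j-\bar P\,\partial\bar s_j . \tag{3.3}$$
Near $z_0$ we have $|E_j|\le C_1|P|$ and $|s|\le C_1|z-z_0|$, where $C_1$ is independent of $j$ and $M$. We fix
$$M\ge\max\big(C_1^2/2,\ 2C_1|\omega|/|b|\big). \tag{3.4}$$
Then $\Phi_j$ converges in $C^2$ to a function $\Phi$ with
$$\Phi\ge\varphi+\tfrac12|z-z_0|^2,\qquad\Phi(z_0)=\psi(z_0). \tag{3.5}$$

*Step 2: a maximum point.* Put $r_j(z)=u_j(z',g(z'))$ and $G_j=(u_j-r_j)/P$. Both functions are holomorphic near $z_0$. Choose $\rho$ so small that everything above is defined on a neighbourhood of $\bar B(z_0,2\rho)$, and so that $|r_j|\le e^{\gamma\lambda_j}$ and $\varphi>\gamma$ on this ball. By (2.1), $|PG_j|\le e^{\lambda_j(\varphi+o(1))}$ on the ball. It follows that
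$$|G_j|\le e^{\lambda_j(\varphi+o(1))}\quad\text{uniformly on }\bar B(z_0,\rho). \tag{3.6}$$
This is immediate where $|P|\ge1/\lambda_j$. At the other points we use the maximum principle in $z_d$ on the disc $|z_d-g(z')|\le1/\lambda_j$.

By (2.2) and (a), there are $w_j\to z_0$ with $|G_j(w_j)|\ge e^{\lambda_j(\psi(z_0)-o(1))}$. So the maximum of $|G_j|e^{-\lambda_j\Phi_j}$ over $\bar B(z_0,\rho)$ is at least $e^{-o(\lambda_j)}$. Let it be attained at $z_j$. From (3.5) and (3.6) we get
$$z_j\to z_0,\qquad|G_j(z_j)|=e^{\lambda_j(\psi(z_0)+o(1))}. \tag{3.7}$$

Let $\ell_j$ be a branch of $\log G_j$ near $z_j$. For large $j$, the function $\operatorname{Re}\ell_j-\lambda_j\Phi_j$ has an interior maximum at $z_j$. The first order condition is $\nabla\ell_j(z_j)=i\lambda_j\theta_j(z_j)$. The second order condition gives $\operatorname{Re}(v\cdot\ell_j''(z_j)v)\le C\lambda_j|v|^2$ for all $v\in\mathbb C^d$. We multiply $v$ by unimodular numbers and polarize, and find $|\ell_j''(z_j)|\le C'\lambda_j$.

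*Step 3: the equation at the maximum point.* From now on all functions are evaluated at $z_j$, so that $P\to0$. The product rule and the two conditions just obtained give
$$\frac{\mathcal L_j(PG_j)}{\lambda_jG_j}=\lambda_jP\,p_j(z_j,\theta_j)-i\nu\cdot\nabla_\xi p_j(z_j,\theta_j)+O\big(|P|+\lambda_j^{-1}\big). \tag{3.8}$$
Since $\mathcal L_j(PG_j)=-\mathcal L_jr_j$, the left side tends to $0$ by the Cauchy estimates, (a) and (3.7). Since $\nabla_\xi p_j(z_j,\theta_j)\to-2\omega$, the second term on the right tends to $2ib$.

For the first term, we expand $p_j(z_j,\cdot)$ about its zero $\xi_j$ and use (3.3):
$$p_j(z_j,\theta_j)=4iMb\,\bar P-2\,\omega\cdot E_j+o(1)|P| .$$
By (3.4), $|2\omega\cdot E_j|\le M|b||P|$. We divide (3.8) by $ib$ and take real parts. The result is
$$o(1)\ \ge\ \lambda_j|P|^2\big(3M-o(1)\big)+2,$$
which is impossible for large $j$. ∎

### 3.2. Growth of waves in the complex domain

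To use Theorem 3.2 we need many points at which (b) holds. These are supplied by the periodicity.

**Lemma 3.3.** *Let $u$ be a wave with $\|c\|\le\delta\le1/4$. Then $u$ extends holomorphically to $|y|<2\sigma$. For such $y$ put*
$$N(y)^2=\sum_k|a_k|^2e^{-2k\cdot y},\qquad\pi_y(k)=|a_k|^2e^{-2k\cdot y}/N(y)^2 .$$
*Then $\log N$ is convex, and*
$$\sum_k\big(|k|^2/\lambda^2-1\big)^2\pi_y(k)\le9\delta^2,\qquad|\nabla\log N|\le\lambda\sqrt{1+3\delta}. \tag{3.9}$$
*Moreover, there is a constant $C=C(\Lambda,\sigma)$ such that*
$$|u(x+iy)|\le C\lambda^{d/2}N(y)\qquad\text{for }|y|\le\sigma,\ \lambda\ge C. \tag{3.10}$$

*Proof.* Let $m(k)=|k|^2+\lambda^2$. Let $w>0$ be a weight with $w(k)\le e^{2\sigma|k-l|}w(l)$ and $mwa\in\ell^2$. We write (3.1) in terms of Fourier coefficients and apply Young's inequality:
$$\big\|(|k|^2-\lambda^2)\,wa\big\|_{\ell^2}\le\delta\,\|mwa\|_{\ell^2}. \tag{3.11}$$

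First take $w=e^{2\sigma\min(|k|,R)}$. For $|k|\ge2\lambda$ we have $|k|^2-\lambda^2\ge3m/5$, so the part of $mwa$ on these $k$ has at most half the norm of $mwa$. Hence $\|mwa\|_{\ell^2}\le10\lambda^2e^{4\sigma\lambda}\|u\|$. Letting $R\to\infty$ gives the extension.

Next take $w=e^{-k\cdot y}$, and write $m=(|k|^2-\lambda^2)+2\lambda^2$ in (3.11). This gives the first inequality in (3.9). The second follows from it, because $\nabla\log N=-\sum_k k\,\pi_y(k)$. Convexity is Hölder's inequality.

Finally, $N(y)^2$ is the mean of the periodic function $|u(\cdot+iy)|^2$. So (3.10) follows from (3.9) and the sub-mean value inequality for $|u|^2$ on a ball of radius $1/\lambda$. ∎

Now let the $u_j$ be waves with $\|u_j\|=1$. For $|y|<\sigma$ put
$$\psi_j=\lambda_j^{-1}\log|u_j|,\qquad H_j=\lambda_j^{-1}\log N_j .$$
By (3.9), after passing to a subsequence, $H_j$ converges uniformly to a convex 1-Lipschitz function $H$ with $H(0)=0$. By (3.10),
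$$H_j(y)\le\max_x\psi_j(x+iy)\le H_j(y)+o(1).$$
So Proposition 2.2 applies, and along a further subsequence $\psi_j\to\psi$ in $L^1_{\rm loc}$. The limit is $\Lambda$-periodic. The upper bound passes to the limit by the sub-mean value inequality, and the lower bound does so by (2.1). Thus
$$\max_x\psi(x+iy)=H(y). \tag{3.12}$$

We call $y$ *regular* if it has the following two properties.

1. The conclusion of Proposition 2.3 holds at $y$.
2. For each $e\in\Lambda^*\setminus\{0\}$ with $e\cdot\nabla H(y)=0$, the function $H$ is constant on an open segment parallel to $e$ which contains $y$.

Almost every $y$ is regular. Indeed, suppose that $H$ is differentiable at $y$ and that the second property fails for a given $e$. Then $y$ is an endpoint of the interval on which the restriction of $H$ to $y+\mathbb Re$ is minimal. Each line parallel to $e$ contains at most two such points. We conclude by Fubini's theorem, since $\Lambda^*$ is countable.

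**Proposition 3.4.** *If $y_0$ is regular, then $\omega(y_0):=-\nabla H(y_0)$ is a unit vector, and*
$$\psi(x+iy_0)=H(y_0)\qquad\text{for every }x\in\mathbb R^d .$$

*Proof.* We first show that $\omega=-\nabla H(y)$ is a unit vector at every point $y$ where $H$ is differentiable. For small real $h$,
$$\sum_k\pi_{j,y}(k)\,e^{-2(k-\lambda_j\omega)\cdot h}=\exp\big(2\lambda_j[H_j(y+h)-H_j(y)+\omega\cdot h]\big).$$
Let $\eta>0$. Choose $t>0$ so that $H(y+h)-H(y)+\omega\cdot h<\eta t/2$ whenever $h$ is $\pm t$ times a coordinate vector. For large $j$, Markov's inequality shows that the set $\{|k_i-\lambda_j\omega_i|>\eta\lambda_j\}$ has $\pi_{j,y}$-measure at most $2e^{-\eta t\lambda_j}$. So $k/\lambda_j\to\omega$ in probability. By (3.9) and (3.2), $|k|/\lambda_j\to1$ in probability. Hence $|\omega|=1$.

Next we show that $H$ is affine near $y_0$ on the line in the direction $v=\nabla H(y_0)$. Choose $A$ so large that the closed ball of radius $1/A$ about $y_0$ lies in $|y|<\sigma$, and
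$$H(y_0+h)\le H(y_0)+v\cdot h+A|h|^2\qquad\text{for }|h|\le1/A. \tag{3.13}$$
Let $l\le H$ be the tangent affine function at any point of differentiability, and let $v_1$ be its gradient, which is a unit vector. With $h=(v_1-v)/(2A)$, inequality (3.13) gives $l(y_0)\le H(y_0)-|v_1-v|^2/(4A)$. So, for $|\tau|\le1/(2A)$,
$$l(y_0+\tau v)=l(y_0)+\tau-\tfrac\tau2|v_1-v|^2\le H(y_0)+\tau .$$
Since $H$ is the supremum of these functions $l$, we get $H(y_0+\tau v)\le H(y_0)+\tau$. Convexity gives the reverse inequality.

Let $Z=\{x:\psi(x+iy_0)=H(y_0)\}$. By (3.12) and upper semicontinuity, $Z$ is nonempty, closed and $\Lambda$-periodic. Let $e$ be either $v$ or a vector of $\Lambda^*$ orthogonal to $v$. In both cases $H(y_0+\tau e)$ is affine for small $|\tau|$. For $x\in Z$, the function
$$t\mapsto\psi(x+iy_0+te)-H\big(y_0+(\operatorname{Im}t)e\big)$$
is therefore subharmonic on a strip about the real axis. It is nonpositive and vanishes at $0$, so it vanishes identically. Thus $Z+\mathbb Re=Z$.

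So $Z$ is invariant under the closed subgroup of $\mathbb R^d/\Lambda$ generated by all these lines $\mathbb Re$. Suppose that a character $e^{ik\cdot x}$, $k\in\Lambda^*$, is trivial on this subgroup. Then $k\cdot v=0$, so $k$ is itself one of the vectors $e$, and therefore $k\cdot k=0$. Hence the subgroup is the whole torus, and $Z=\mathbb R^d$. ∎

### 3.3. The lower bound

We can now state our first main theorem.

**Theorem 3.5.** *Let $d\ge2$, let $\Sigma\subset\mathbb R^d$ be a hypersurface which is not a cylinder, and let $\varepsilon>0$. There are $\delta>0$ and $\lambda_0$, depending only on $\Sigma,\varepsilon,\Lambda$ and $\sigma$, such that*
$$\|u\|_{L^2(\Sigma)}\ge e^{-\varepsilon\lambda}\|u\| \tag{3.14}$$
*for every wave with $\lambda\ge\lambda_0$ and $\|c\|\le\delta$.*

**Remark 3.6.** For $-\Delta+q$ with a fixed analytic potential of any size, the condition $\|c\|\le\delta$ holds automatically for large $\lambda$. So, for every $\varepsilon$, (3.14) holds outside finitely many eigenspaces. The theorem also shows that $\Sigma$ is good for every metric in an analytic neighbourhood of the flat one. This neighbourhood depends on $\Sigma$.

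**Remark 3.7.** Cylinders must be excluded, by Theorem 3.9 below. An exponential loss is also unavoidable in this class of equations. For example, $\Delta u+\lambda^2(1+\delta\cos x_1)u=0$ has solutions $e^{i\mu x_2}f(x_1)$, where $f$ is the periodic ground state of $-d^2/dx_1^2-\lambda^2\delta\cos x_1$. By Agmon's estimates these are exponentially small in $\lambda$ away from $x_1\in2\pi\mathbb Z$.

*Proof of Theorem 3.5.* Suppose the theorem fails. Then there are waves $u_j$ which satisfy (3.2), with $\|u_j\|=1$ and $\|u_j\|_{L^2(\Sigma)}\le e^{-\varepsilon\lambda_j}$. We pass to a subsequence and define $H$ and $\psi$ as in section 3.2. Put
$$X(z')=(z',g(z')),\qquad Y=\operatorname{Im}X,\qquad f_j=u_j\circ X .$$
Choose $r>0$ so that $X$ is holomorphic, and $|Y|<\sigma$, on a neighbourhood of the closed polydisc of radius $2r$.

*Step 1: the data are small on $V$.* By (3.9), (3.10) and the Cauchy estimates, $|f_j|\le C\lambda_j^{d/2}$ and $|\nabla f_j|\le A_j:=C\lambda_j^{d/2+1}$ on $[-2r,2r]^{d-1}$. Let $m_j$ be the maximum of $|f_j|$ on $[-r,r]^{d-1}$. Then $|f_j|\ge m_j/2$ on a real ball of radius $m_j/(2A_j)$, so
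$$m_j^{d+1}\le CA_j^{d-1}e^{-2\varepsilon\lambda_j}.$$
Hence $m_j\le e^{-\varepsilon\lambda_j/(d+1)}$ for large $j$. On the polydisc we also have $|f_j|\le e^{3\sigma\lambda_j}$ for large $j$.

The two constants theorem, applied in the two half discs, gives the following statement in one variable. If $|f|\le e^{3\sigma\lambda}$ on the disc of radius $r$ and $|f|\le e^{-a\lambda}$ on its real diameter, where $f$ is holomorphic and $a>0$, then $|f|\le e^{-a\lambda/2}$ on a concentric disc whose radius depends only on $a,\sigma,r$. We apply this in each variable in turn. We obtain $\varepsilon_1>0$ and a polydisc $D$ about $0$ such that
$$|f_j|\le e^{-\varepsilon_1\lambda_j}\quad\text{on }D \tag{3.15}$$
for large $j$. We shrink $D$ so that $|Y|<\varepsilon_1$ on $D$. Then $H\circ Y>-\varepsilon_1$ on $D$.

*Step 2: the dominant covector is glancing.* Call $z'\in D$ *admissible* if $y_0=Y(z')$ is regular. We apply Theorem 3.2 at $z_0=X(z')$. By Proposition 3.4, $\psi(z_0)=H(y_0)>-\varepsilon_1$, so (3.15) gives (a). By (3.12), (3.13) and Proposition 3.4, (b) holds with
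$$\varphi(z)=H(y_0)+\nabla H(y_0)\cdot(y-y_0)+A|y-y_0|^2,$$
for which $-2i\,\partial\varphi(z_0)=\omega(y_0)$. Therefore
$$\omega(Y(z'))\cdot\nu(z')=0\qquad\text{at every admissible }z'. \tag{3.16}$$

*Step 3: the Hessian $g''$ is singular.* Since $\Sigma$ is not flat, $\nabla g$ is not constant. So there is a nonempty open set $D_0\subset D$ on which $\operatorname{Im}\nabla g\ne0$ and $g''$ has constant rank. On $D_0$ the vector $\nu$ is not a multiple of a real vector, so that
$$|\nu\cdot\nu|<|\nu|^2 . \tag{3.17}$$
The map $Y:D_0\to\mathbb R^d$ is a submersion. Indeed, a real vector which annihilates the range of $dY$ also annihilates $X'\mathbb C^{d-1}=\nu^\perp$. It is then a multiple of $\nu$, and so it is zero. It follows that the admissible points are dense in $D_0$.

Fix an admissible $z'\in D_0$. Let $\omega=\omega(Y(z'))$, and let $B$ be the matrix of Proposition 2.3 at $Y(z')$. For admissible $z'+h$, equation (3.16) gives
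$$\omega\cdot(\nu'h)-(B\nu)\cdot\operatorname{Im}(X'h)=o(|h|). \tag{3.18}$$
The left side is real linear in $h$, and these $h$ are dense near $0$. So the left side vanishes for all $h\in\mathbb C^{d-1}$.

The conjugate linear part of this identity says that $(B\nu)\cdot\overline{X'h}=0$ for all $h$. Hence $B\nu=\beta\bar\nu$ for some $\beta\in\mathbb C$. Because $B$ is real and positive semidefinite,
$$|\beta|\,|\nu|^2=|\nu\cdot B\nu|\le\bar\nu\cdot B\nu=|\beta|\,|\nu\cdot\nu| .$$
By (3.17), $\beta=0$. Now (3.18) reduces to $g''(z')\omega'=0$. Here $\omega'\ne0$, since $|\omega|=1$ and $\omega_d=\nabla g\cdot\omega'$ by (3.16).

So $g''$ is singular at $z'$, and hence on all of $D_0$. On a small ball $D_1\subset D_0$ we choose a nowhere vanishing holomorphic vector field $n$ with $g''n=0$.

*Step 4: a constant tangent vector.* We claim that there is a vector $v\in\mathbb C^d\setminus\{0\}$ with $v\cdot\nu\equiv0$ on $D$. Put $W=X'n$, which is holomorphic and nowhere zero. There are two cases.

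Suppose first that $W\cdot\bar\nu\equiv0$ on $D_1$. The function $(z',w)\mapsto W(z')\cdot\overline{\nu(\bar w)}$ is holomorphic and vanishes for $w=\bar z'$, so it vanishes identically. We may take $v=\overline{W(z')}$ for any fixed $z'\in D_1$.

Otherwise $W\cdot\bar\nu\ne0$ at some admissible point $z_1'\in D_1$. Put $y_1=Y(z_1')$, $v=\omega(y_1)$ and $F=v\cdot\nu$. The function $F$ is holomorphic. It is constant along the integral curves of $n$, because $g''n=0$. By (3.16), it vanishes on the fibre $S=Y^{-1}(y_1)\cap D_1$, which is a real analytic manifold of dimension $d-2$.

At $z_1'$, the map $X'$ sends a basis of $TS$ to $d-2$ independent real vectors in $\nu^\perp$. Being real, these vectors are independent over $\mathbb C$ and lie in $\bar\nu^\perp$, whereas $W\notin\bar\nu^\perp$. So a basis of $TS$, together with $n$, is a complex basis of $\mathbb C^{d-1}$. We now flow $S$ along $n$ for short real times. This gives a real analytic map from a neighbourhood of $0$ in $\mathbb R^{d-1}$ into $\{F=0\}$, and its holomorphic extension is locally invertible. Hence $F\equiv0$, and the claim is proved.

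At real points $\nu$ is real. So $\operatorname{Re}v$ and $\operatorname{Im}v$ are tangent to a piece of $\Sigma$, and one of them is nonzero. Thus $\Sigma$ is a cylinder, which is a contradiction. ∎

### 3.4. Injectivity and persistent hypersurfaces

Here we determine when $\mathcal R$ has a kernel on infinitely many eigenspaces. We write $L=L(\Sigma)$.

**Lemma 3.8.** *Let $u\not\equiv0$ be real analytic on $\mathbb R^d$ and vanish on $\Sigma$. Then $L$ is the largest linear subspace $E$ such that $u=0$ on $\Sigma+E$. If the zero set of $u$ is $\Lambda$-periodic, then $L$ is spanned by vectors of $\Lambda$.*

*Proof.* A vector $v\in L$ is a tangent field on $\Sigma$, so $x+tv\in\Sigma$ for $x\in\Sigma$ and small $t$. By analyticity, $u=0$ on $\Sigma+L$. If $E\not\subset L$, then $E$ is transversal to $\Sigma$ somewhere. So $\Sigma+E$ has interior points, and $u$ cannot vanish on it.

In the periodic case, $u$ vanishes on $\Sigma+E$, where $E$ is the identity component of the closure of $L+\Lambda$. Hence $E=L$. So the image of $L$ in $\mathbb R^d/\Lambda$ is a subtorus. ∎

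This brings us to the second main theorem.

**Theorem 3.9.** *Let $\mathbb R^d/\Lambda$ be any flat torus, $d\ge2$, and let $\Sigma$ be a hypersurface.*

*(a) Suppose that $\Sigma$ is persistent for $-\Delta+q$, where $q$ is real valued and analytic. Then $\Sigma$ is a cylinder, and $L$ is spanned by vectors of $\Lambda$. If $d=2$, then $\Sigma$ lies in a closed geodesic.*

*(b) $\Sigma$ is persistent for $-\Delta$ if and only if some eigenfunction vanishes on $\Sigma$ and, in addition, either $\Sigma$ is flat or $L\cap\Lambda^*\ne\{0\}$.*

**Remark 3.10.** On the square torus the condition in (b) says that $\Sigma$ is a cylinder contained in a nodal set. This special case can also be deduced from [4], using the fact that a hypersurface of zero Gauss–Kronecker curvature is ruled. That route does not give (a) for $q\neq0$, and it gives no estimate for degenerate $\Sigma$.

*Proof of Theorem 3.9.* Part (a) follows from Theorem 3.5, Remark 3.6 and Lemma 3.8.

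For (b), let $E$ be the orthogonal complement of $L$ in $\mathbb R^d$, and write $k=k_L+k_E$. An eigenfunction which vanishes on $\Sigma$ vanishes on $\Sigma+L$. We group its Fourier terms according to the value of $k_L$. Distinct characters of $L$ are linearly independent, so each group vanishes on $\Sigma$. It is therefore enough to consider eigenfunctions of the form
$$u(x)=e^{im\cdot x}w(x_E),\qquad w=\sum_{\xi\in\Xi}b_\xi e^{i\xi\cdot x},\qquad b_\xi\ne0 . \tag{3.19}$$
Here $m\in L$, the finite set $\Xi\subset E$ satisfies $m+\Xi\subset\Lambda^*$, all points of $\Xi$ have the same length $\mu$, and $\lambda^2=|m|^2+\mu^2$.

*Sufficiency.* Let $u$ as in (3.19) vanish on $\Sigma$. If $e\in L\cap\Lambda^*$ is nonzero, then the functions $e^{ije\cdot x}u$, $j\ge1$, vanish on $\Sigma$. They are eigenfunctions, with eigenvalues $|m+je|^2+\mu^2\to\infty$.

If $\Sigma$ is flat, then $\Sigma\subset\{x\cdot n=t\}$ for a unit vector $n$. A single exponential has no zeros, so $\Xi=\{\pm\mu n\}$ with $\mu>0$. The functions $e^{ijm\cdot x}\sin\big(j\mu(x\cdot n-t)\big)$ are eigenfunctions of frequency $j\lambda$, and they vanish on $\Sigma$.

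*Necessity.* Let $\Sigma$ be persistent and not flat, so that $\dim E\ge2$. Take $u_j$ as in (3.19), vanishing on $\Sigma$, with $\lambda_j\to\infty$. A piece of $\Sigma$ is the product of an open subset of $L$ and a hypersurface $\Sigma'\subset E$. By the definition of $L$, $\Sigma'$ is not a cylinder.

By Lemma 3.8, $\Gamma=\Lambda^*\cap E$ is a lattice of full rank in $E$. Each $\Xi_j$ lies in a coset of $\Gamma$, and $\mu_j>0$ because $w_j$ has zeros. So $w_j$ is a wave on $E$, for the lattice dual to $\Gamma$, with $c=0$ and frequency $\mu_j$. It vanishes on $\Sigma'$. By Theorem 3.5, the $\mu_j$ are bounded, and hence $|m_j|\to\infty$.

The set $\Xi_j$ does not lie in an affine hyperplane of $E$. For if $v\cdot\xi$ were constant on $\Xi_j$, with $v\in E\setminus\{0\}$, then the zero set of $w_j$ would be invariant under $\mathbb Rv$. By Lemma 3.8, $\Sigma'$ would be a cylinder.

Choose $\xi_j\in\Xi_j$. The sets $\Xi_j-\xi_j$ are uniformly bounded subsets of $\Gamma$, so along a subsequence they all equal one set. This set lies on a sphere with centre $-\xi_j$. It lies in no affine hyperplane, so it determines the centre. Hence $\xi_j$ does not depend on $j$, and
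$$m_j-m_1=(m_j+\xi_j)-(m_1+\xi_1)\in L\cap\Lambda^* .$$
This vector is nonzero for large $j$. ∎

## 4. Nodal intersections and spherical means

Here we give two consequences. The first extends the intersection bound of Bourgain and Rudnick [5] for curved hypersurfaces. The passage from a growth estimate to a bound on zeros is standard; see [7, 12].

**Corollary 4.1.** *Let $\Sigma$ be a hypersurface which is not a cylinder, and let $K\subset\Sigma$ be compact. There are $\delta,\lambda_0,C>0$ such that every wave with $\lambda\ge\lambda_0$ and $\|c\|\le\delta$ satisfies*
$$\mathcal H^{d-2}\big(K\cap\{u=0\}\big)\le C\lambda .$$

*Proof.* We cover $K$ by finitely many graphs and normalize $\|u\|=1$. It is enough to bound the zero set of $f=u\circ X$ in a real ball $B_r\subset\mathbb R^{d-1}$. By Lemma 3.3, we may assume that $f$ is holomorphic, with $|f|\le e^{C\lambda}$, on the complex ball of radius $6r$.

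Fix small balls in $B_r$ about the $d$ vertices of a nondegenerate simplex. We take them so small that, for some $a>0$, every affine hyperplane has distance at least $a$ from one of them. By Theorem 3.5, the $i$th ball contains a point $q_i$ with $|f(q_i)|\ge e^{-C\lambda}$. By Jensen's formula, $f$ has at most $C\lambda$ zeros in $B_r$ on each line through $q_i$. This proves the case $d=2$.

For $d\ge3$, the zero set is a countable union of analytic submanifolds of dimension at most $d-2$. At each point of a stratum of dimension $d-2$, the affine tangent plane has distance at least $a$ from some $q_i$. The radial projection from this $q_i$ to the unit sphere has Jacobian at least $a(2r)^{1-d}$ at that point. The area formula, applied to each of the $d$ projections, gives the bound. ∎

For a continuous $\Lambda$-periodic function $f$, let $\mathcal Mf(x,r)$ be the mean of $f$ over the sphere with centre $x$ and radius $r$. Let $\mathcal M_\Sigma f$ be its restriction to $\Sigma\times(0,\infty)$. The related stationary sets of the wave equation were described in [2] for data supported inside a crystallographic domain. We need no condition on the support.

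**Corollary 4.2.** *The kernel of $\mathcal M_\Sigma$ is infinite dimensional if and only if $\Sigma$ satisfies the condition of Theorem 3.9(b). Otherwise the kernel consists of trigonometric polynomials of bounded degree.*

*Proof.* Let $f_\lambda$ be the component of $f$ in the eigenspace of $-\Delta$ with eigenvalue $\lambda^2$. The heat kernel is radial, so $\mathcal Mf(x,\cdot)=0$ implies $\sum_\lambda e^{-t\lambda^2}f_\lambda(x)=0$ for all $t>0$. Hence every $f_\lambda(x)$ is zero. Conversely, $\mathcal Mf_\lambda(x,r)$ is a multiple of $f_\lambda(x)$, so every eigenfunction which vanishes on $\Sigma$ lies in the kernel. The result now follows from Theorem 3.9(b). ∎

## 5. Conclusion

We have analysed the restriction of waves on a torus to a real analytic hypersurface through its 2–1 canonical relation. The branches of the complexified relation were treated separately, and a single non-glancing branch was shown to be always visible. Convexity and periodicity then showed that one covector dominates at almost every complex point of a non-flat hypersurface. Small data force this covector to be glancing, which is possible only on a cylinder. This gave the lower bound of Theorem 3.5 for all eigenfunctions of large frequency, and the classification in Theorem 3.9.

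Our bound is weaker than the uniform bound $\|u\|_{L^2(\Sigma)}\ge c\|u\|$, which Bourgain and Rudnick proved for the square torus and curved $\Sigma$ when $d\le3$, and conjectured for $d\ge4$ [5]. We do not prove that conjecture. Nor do we treat persistent hypersurfaces of the round sphere. The argument of section 3.1 is local, so the main ingredient needed for other geometries is a substitute for Proposition 3.4.
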